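\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url,hyperref,stmaryrd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ih}{\mathfrak{h}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Go}{\mathsf{G}_0}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Tor}{Tor}

\title[The largest multiplicities of graded algebras]{The largest multiplicities of graded algebras and of tangent cones of monomial curves}
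\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a standard graded algebra over an arbitrary field, of codimension $c$ and defined in degrees at most $d$.
We show that if the multiplicity of $G$ exceeds $d^{c+1}/(d+1)$, then $G$ is Cohen--Macaulay, has at most $c+1$ equations,
and has multiplicity $(d^{c+1}+d^{c-2j})/(d+1)$ for some $0\le j\le c/2$.
The threshold is optimal, and each of these values is attained by the tangent cone of a monomial curve.
This strengthens a theorem of A. Sammartano.
For the proof we establish the Eisenbud--Green--Harris and lex-plus-powers conjectures in positive characteristic, for regular sequences of forms of one degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $P=\Bbbk[x_1,\ldots,x_n]$ be a polynomial ring over a field, let $J\subseteq P$ be a homogeneous ideal of height $c$ generated in degrees at most $d$, where $d\geq 2$, and let $G=P/J$.
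B\'ezout's theorem bounds the multiplicity $e(G)$ by $d^c$, and only complete intersections reach this value.
Estimates for the distance from $d^c$ in the remaining cases were found in \cite{CD21,E09,HMMS15}.

More precise results are known when $G$ is the tangent cone of a monomial curve, that is, the associated graded ring of $\Bbbk\llbracket\Lambda\rrbracket$ for a numerical semigroup $\Lambda$.
Here $e(G)$ is the least positive element of $\Lambda$.
Answering a question of Herzog and Stamate \cite{HS17}, Sammartano \cite{S19} proved that if such a tangent cone is not a complete intersection, then
\begin{equation}\label{EqOld}
e(G)\leq d^c-(d-1)d^{c-2},
\end{equation}
and that in the case of equality $G$ is a Cohen--Macaulay almost complete intersection.
He noted that the Eisenbud--Green--Harris conjecture \cite{EGH93} would give \eqref{EqOld} for all standard graded algebras.
That conjecture and the stronger lex-plus-powers conjecture were recently proved in characteristic zero, in two preprints of OpenAI \cite{O26a,O26b} that rely on complex topology.
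As far as we know, \eqref{EqOld} has remained open for general $G$ in positive characteristic.
Moreover, \eqref{EqOld} accounts only for the first gap below $d^c$.

\begin{que}\label{Question}
How large must $e(G)$ be, in terms of $c$ and $d$, to force $G$ to be Cohen--Macaulay? Which multiplicities occur in that range?
\end{que}

We answer both parts over every field.
Theorem \ref{Theorem} states that if
$$
e(G)>\frac{d^{c+1}}{d+1},
$$
then $G$ is Cohen--Macaulay, $J$ has at most $c+1$ generators, and $e(G)$ is one of the numbers
\begin{equation}\label{EqValues}
e_j(c,d)=\frac{d^{c+1}+d^{c-2j}}{d+1}=d^c-(d-1)\sum_{i=1}^{j}d^{c-2i},\qquad 0\leq j\leq c/2 .
\end{equation}
The value $e_0$ is the B\'ezout bound and $e_1$ is the bound \eqref{EqOld}.
Thus Sammartano's theorem, including the case of equality, holds for all standard graded algebras, and the gap it describes is the first of $\lfloor c/2\rfloor$.
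The later gaps and the Cohen--Macaulay threshold appear to be new also in characteristic zero, and for monomial curves.
By Proposition \ref{PropositionCurves} every value \eqref{EqValues} comes from a monomial curve, and by Proposition \ref{PropositionThreshold} the threshold is optimal for all $c$ and $d$.

The proof compares $J$ with a monomial ideal in order to find a linear syzygy of $J$.
The syzygy exhibits inside $J$ a specialization of an ideal of Huneke and Ulrich \cite{HU85}, which permits an induction on $c$.
The comparison is Theorem \ref{TheoremEGH}: the Eisenbud--Green--Harris and lex-plus-powers conjectures hold in every characteristic for regular sequences of forms of one degree.
This includes the original conjecture on quadrics.

The plan of the proof of Theorem \ref{TheoremEGH} is that of \cite{O26a,O26b}.
One looks for commuting linear forms with coefficients in a division algebra.
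They are obtained as roots of long sums that are constrained to lie in a base point free linear system, and the division property is deduced from a divisibility of ranks.
Our contribution is a different choice of summands, namely products of independent linear forms, together with an algebraic proof of the divisibility (Lemma \ref{LemmaLocal} and Proposition \ref{PropositionDivisibility}).
This takes the place of the topological $K$-theory in \cite{O26a}.

\section{Regular sequences and pure powers}\label{SectionPowers}

The goal of this section is Theorem \ref{TheoremEGH}, which is the only statement from it that is used later.

Let $K$ be a field containing an algebraically closed field, and let $d\geq2$.
By a \emph{division $K$-algebra} we mean a division ring containing $K$ in its center and of finite dimension over $K$.
Unmarked tensor products are over $K$, or over $\kappa$ for algebras over a field $\kappa$.
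If $V$ is a finite dimensional $K$-vector space, a subspace $W\subseteq\Sym^dV$ is \emph{base point free} if the ideal it generates in $\Sym V$ contains a power of the ideal $(V)$.

\begin{thm}\label{TheoremRoot}
Let $D$ be a division $K$-algebra, let $W\subseteq\Sym^dV$ be base point free, and let $W'\subsetneq W$ be a subspace.
There exist a field $K'\supseteq K$, a division $K'$-algebra $D'$ containing $D$ as a $K$-subalgebra, and a linear form $t\in D'\otimes V$ whose coefficients commute with $D$, such that in $D'\otimes\Sym V$ we have
$$
t^d\in K'\otimes W,\qquad t^d\notin K'\otimes W'.
$$
\end{thm}

We begin with the construction.
It is a version of the generalized Clifford algebras used in \cite{HUB91} to produce linear matrix factorizations.
Write $d=d'q$, where $q$ is the largest power of the characteristic dividing $d$ (and $q=1$ in characteristic zero).
Let $\omega\in K$ be a root of unity of order $d'$.
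Fix a basis $\{v_a\}$ of $V$.
For $N\geq0$, let $Y_N$ be the polynomial ring over $K$ in variables $y_{k,j,a}$, where $1\leq k\leq N$ and $j\in\ZZ/d$, and let $\LL_N$ be its fraction field.
Put
$$
\ell_{k,j}=\sum_a y_{k,j,a}v_a,\qquad \Pi_k=\ell_{k,0}\ell_{k,1}\cdots\ell_{k,d-1}\in Y_N\otimes\Sym^dV.
$$
Let $\tau_k$ be the automorphism of $D\otimes Y_N$ that sends $y_{k,j,a}$ to $y_{k,j+1,a}$ and fixes $D$ and the other variables.
Define the iterated skew polynomial ring $E_N=(D\otimes Y_N)[\sigma_1,\ldots,\sigma_N]$ by the rules
$$
\sigma_kb=\tau_k(b)\sigma_k\quad(b\in D\otimes Y_N),\qquad \sigma_l\sigma_k=\omega\sigma_k\sigma_l\quad(k<l).
$$
It is Noetherian, and it is graded by $\deg\sigma_k=1$, with $D\otimes Y_N$ in degree $0$.
The elements $\sigma_k^d$ are central.

The linear forms $t_k=\ell_{k,0}\sigma_k$ satisfy $t_k^d=\Pi_k\sigma_k^d$ and $t_lt_k=\omega t_kt_l$ for $k<l$.
Let $t=t_1+\cdots+t_N$.
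The quantum binomial theorem gives $t^{d'}=\sum_kt_k^{d'}$.
These summands commute, so raising to the power $q$ yields
\begin{equation}\label{EqPower}
t^d=\sum_{k=1}^N\Pi_k\sigma_k^d .
\end{equation}
For a linear functional $\varphi$ on $\Sym^dV$ we thus obtain a central element
$$
z_N(\varphi)=\varphi(t^d)=\sum_{k=1}^N\varphi(\Pi_k)\sigma_k^d .
$$
The same notation is used when $\varphi$ has coefficients in a commutative $K$-algebra.
Let $\varphi_1,\ldots,\varphi_m$ be a basis of the annihilator $W^\perp$ of $W$.
We will show that, for large $N$, imposing $z_N(\varphi_1)=\cdots=z_N(\varphi_m)=0$ and localizing produces a division algebra.
The hypothesis on $W$ is used only in the next lemma.

\begin{lemma}\label{LemmaIrreducible}
Let $\kappa\supseteq K$ be a field, let $0\neq\varphi\in\kappa\otimes W^\perp$, and let $y$ denote the variables $y_{N,j,a}$, where $N\ge1$.
Then $\pi=\varphi(\Pi_N)$ is irreducible in $\kappa[y]$, and the fraction field of $\kappa[y]/(\pi)$ is purely transcendental over $\kappa$.
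\end{lemma}

\begin{proof}
Products of linear forms span $\Sym^dV$, so $\pi\neq0$.
The polynomial $\pi$ is multilinear and symmetric in the $d$ groups of variables indexed by $j$.
Its irreducible factors therefore determine a partition of the groups, which is invariant under all permutations.
If $\pi$ is reducible, the parts must be singletons, and by symmetry $\pi$ is a scalar multiple of $\prod_j\lambda(\ell_{N,j})$ for a nonzero functional $\lambda$ on $\kappa\otimes V$.
Then $\varphi$ is a multiple of evaluation at $\lambda$, so $\lambda$ is a base point of $W$, a contradiction.
For the last assertion, solve $\pi=0$ for one of the variables that occur in it.
\end{proof}

Let $B$ be a left Noetherian ring graded by $\ZZ$ or $\ZZ^2$.
We write $\Go(B)$ for the Grothendieck group of finitely generated graded left $B$-modules.
The shift by $-1$ in the first grading is denoted by $s$, and that in the second grading by $h$.
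We use two standard facts, see \cite[\S5]{Q73}.
First, if $w$ is central and homogeneous, a module killed by a power of $w$ has a class in $\Go(B/(w))$, which is additive on exact sequences.
Second, localization at a central homogeneous multiplicative set is surjective on $\Go$, with kernel generated by the classes of torsion modules.
The next lemma is also well known; we include a proof for the graded case.

\begin{lemma}\label{LemmaInvariance}
Suppose that $B$ is an algebra over a field $\kappa$.
Let $\Omega$ be a localization of a polynomial ring over $\kappa$ in finitely many variables of degree $0$.
Then base change $\Go(B)\to\Go(B\otimes\Omega)$ is an isomorphism.
\end{lemma}

\begin{proof}
Since localization is surjective on $\Go$, it suffices to show for one variable $y$ that $\Go(B)\to\Go(B[y])$ is surjective and that $\Go(B)\to\Go(B\otimes\kappa(y))$ is injective.

Let the $B[y]$-module $M$ be generated by a finitely generated graded $B$-submodule $M_0$, and set $M_i=M_0+yM_0+\cdots+y^iM_0$.
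The surjections $y\colon M_{i+1}/M_i\to M_{i+2}/M_{i+1}$ are bijective from some index $i$ on.
For this $i$ the sequence
$$
0\to M_i[y]\to M_{i+1}[y]\to M\to0,
$$
whose first map is given by $u\mapsto u\otimes y-yu\otimes 1$, is exact, by induction on the degree in $y$.
This proves surjectivity.
The map $[M]\mapsto[M/yM]-[0:_My]$ from $\Go(B\otimes\kappa[y]_{(y)})$ to $\Go(B)$ vanishes on $y$-torsion modules.
It thus factors through $\Go(B\otimes\kappa(y))$ and gives a left inverse of base change.
\end{proof}

We now describe the passage from $N$ to $N-1$.
Let $N\geq1$, let $\Gamma$ be a commutative $K$-algebra essentially of finite type, and let $\varphi\in\Gamma\otimes W^\perp$.
Put
$$
A=E_{N-1}\otimes\Gamma,\quad w=z_{N-1}(\varphi),\quad B=A/(w),\quad \sigma=\sigma_N,\quad \pi=\varphi(\Pi_N)\in\Gamma[y].
$$
Then $E_N\otimes\Gamma=A[y][\sigma]$ and $z_N(\varphi)=w+\pi\sigma^d$.
We have $\sigma b=\tau(b)\sigma$ for $b\in A[y]$, where $\tau$ acts on $y$ as $\tau_N$ and multiplies the elements of degree $i$ of $A$ by $\omega^i$.
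Let $F$ be a finitely generated graded $E_N\otimes\Gamma$-module killed by $z_N(\varphi)$.
The kernel and cokernel of $\sigma$ on $F$ are finitely generated $B[y]$-modules, and we set
$$
\res F=[F/\sigma F]-s[0:_F\sigma]\in\Go(B[y])=\Go(B).
$$
We also have the homomorphism
$$
\partial\colon\Go(A)\to\Go(B),\qquad \partial[M]=[M/wM]-s^d[0:_Mw].
$$

\begin{lemma}\label{LemmaLocal}
If $\Gamma=\kappa$ is a field and $\varphi\neq0$, then $\res F\in(1-s)\Go(B)+\partial\Go(A)$.
\end{lemma}

\begin{proof}
By Lemma \ref{LemmaIrreducible}, $\OO=\kappa[y]_{(\pi)}$ is a discrete valuation ring whose residue field $\kappa'$ is purely transcendental over $\kappa$.
Since $\tau(\pi)=\pi$, the automorphism $\tau$ acts on $\OO$ and on $\kappa'$.
Let $\Omega$ be one of $\kappa[y]$, $\OO$, $\kappa(y)$, $\kappa'$.
By Lemma \ref{LemmaInvariance} we identify $\Go(B\otimes\Omega)$ with $\Go(B)$, and likewise for $A$.
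These identifications are compatible with $\partial$ and with localization.
Under them the map
$$
\spe\colon\Go(B\otimes\OO)\to\Go(B\otimes\kappa'),\qquad [M]\mapsto[M/\pi M]-[0:_M\pi]
$$
is the identity, as one checks on modules extended from $B$.
Twisting by $\tau$ is also the identity on $\Go(B\otimes\Omega)$, because an extended module $M\otimes\Omega$ has the $\tau$-semilinear bijection $u\otimes a\mapsto\omega^{\deg u}u\otimes\tau(a)$.

Let $f$ be a $\tau^i$-semilinear map of degree $i$ between finitely generated graded $A\otimes\Omega$-modules, whose kernel and cokernel are killed by a power of $w$.
Define
$$
\ind f=[\coker f]-s^i[\ker f]\in\Go(B).
$$
As twists by $\tau$ may be ignored, the snake lemma shows that $\ind$ is additive on short exact sequences of maps, and that $\ind(f'f)=\ind f'+s^{\deg f'}\ind f$.

Let $F'=F\otimes_{\kappa[y]}\kappa(y)$.
Then $\sigma$ acts semilinearly on $F'$, with index $\res F$, and $\pi\sigma^d=-w$ on $F'$.
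In particular $F'$ is finitely generated over $A\otimes\kappa(y)$.
Choose a finitely generated graded $A\otimes\OO$-submodule $M\subseteq F'$ with $M[\pi^{-1}]=F'$, and put
$$
M_j=\sum_{i\geq0}\pi^{\lceil(i-j)/d\rceil}\sigma^iM\qquad(j\in\ZZ).
$$
Since $\pi\sigma^dM=wM\subseteq M$, the terms with $i<d$ suffice.
Hence each $M_j$ is finitely generated over $A\otimes\OO$, and
$$
M_j[\pi^{-1}]=F',\qquad M_{j-1}\subseteq M_j,\qquad \sigma M_j\subseteq M_{j+1},\qquad \pi M_{j+d}=M_j.
$$
The quotients $\overline M_j=M_j/M_{j-1}$ are $A\otimes\kappa'$-modules, and $\sigma$ induces maps $f_j\colon\overline M_j\to\overline M_{j+1}$.
Multiplication by $\pi$ identifies $\overline M_{j+d}$ with $\overline M_j$, and then the composite of any $d$ consecutive maps $f_j$ is $-w$.
So $w$ kills the kernel and cokernel of each $f_j$, and similarly those of $\sigma\colon M_j\to M_{j+1}$.
We claim that
$$
\res F=\ind\big(M_{d-1}\xrightarrow{\sigma}M_d\big)
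=\ind\big(M_{d-1}/M_{-1}\xrightarrow{\sigma}M_d/M_0\big)=\sum_{j=0}^{d-1}\ind f_j .
$$
The first equality follows by inverting $\pi$.
The second follows by applying $\spe$, since $\pi$ is a non-zerodivisor on the modules $M_j$.
The third is additivity.
On the other hand,
$$
\partial[\overline M_0]=\ind(f_{d-1}\cdots f_0)=\sum_{j=0}^{d-1}s^{d-1-j}\ind f_j .
$$
Therefore $\res F-\partial[\overline M_0]\in(1-s)\Go(B)$.
\end{proof}

The ring $D\otimes\LL_N$ is a division $\LL_N$-algebra, since it is a domain of finite dimension.
For a finitely generated graded $E_N$-module $F$ we define the Hilbert series
$$
H_F(s)=\sum_i\dim_{D\otimes\LL_N}(F_i\otimes_{Y_N}\LL_N)\,s^i .
$$
In the next proof the $m$ equations are replaced by their generic linear combination, as in the theory of support varieties \cite{AB00}.

\begin{prop}\label{PropositionDivisibility}
Let $N\geq m$, and let $F$ be a finitely generated graded $E_N$-module killed by $z_N(\varphi_1),\ldots,z_N(\varphi_m)$.
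Then $(1-s)^NH_F(s)$ lies in the ideal $\big((1-s^d)^m,(1-s)^{N-m}\big)$ of $\ZZ[s^{\pm1}]$.
\end{prop}

\begin{proof}
Let $C=K[\chi_1,\ldots,\chi_m]$ and $\Phi=\sum_i\chi_i\varphi_i$.
For any $N\ge 0$ we grade $E_N\otimes C$ by $\deg\sigma_k=(1,0)$ and $\deg\chi_i=(0,1)$, so that $z_N(\Phi)$ has degree $(d,1)$.
A finitely generated bigraded module $M$ has a Hilbert series $H_M(s,h)$, defined as above.
Taking kernels and cokernels of the $\sigma_k$ and $\chi_i$ in turn, as in the Hilbert--Serre theorem, shows that $(1-s)^N(1-h)^mH_M(s,h)\in\ZZ[s^{\pm1},h^{\pm1}]$.
Let $\theta_N(M)\in\ZZ[s^{\pm1}]$ be the value of this Laurent polynomial at $h=s^{-d}$.
It is additive in $M$.
Put $\ia_i=\big((1-s^d)^m,(1-s)^i\big)$ for $i>0$, and $\ia_i=(1)$ for $i\leq0$.

\underline{Claim}: if $z_N(\Phi)M=0$ and $\dim C/\ann_C(M)\leq r$, where $r\geq 0$, then $\theta_N(M)\in\ia_{N-r}$.

The proposition is the case $M=F\otimes C$, $r=m$.
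We prove the claim by induction on $N$, the case $N=0$ being trivial.
After filtering $M$, we may assume that it is killed by a homogeneous prime $\pp\subseteq C$ such that $\Gamma=C/\pp$ has dimension at most $r$.
If $\pp=(\chi_1,\ldots,\chi_m)$, then $(1-s)^NH_M$ is already a Laurent polynomial, so $(1-s^d)^m$ divides $\theta_N(M)$.

Otherwise some $\chi=\chi_i$ is nonzero in $\Gamma$.
Form $A$, $w$, $B$, $\res$ and $\partial$ from $\Gamma$ and $\Phi$, using bigraded modules and with $s^dh$ in place of $s^d$ in the definition of $\partial$.
Comparing Hilbert series gives
\begin{equation}\label{EqTheta}
\theta_{N-1}(\res M)=\theta_N(M),\qquad \theta_{N-1}\circ\partial=0 .
\end{equation}
Indeed, $\res$ multiplies Hilbert series by $1-s$, the extension from $B$ to $B[y]$ preserves them (with $\LL_N$ in place of $\LL_{N-1}$), and $\partial$ multiplies them by $1-s^dh$.

Inverting the nonzero homogeneous elements of $\Gamma$ gives a ring $\kappa[\chi^{\pm1}]$, where $\kappa$ is a field.
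Passing to second degree $0$ identifies the localized bigraded modules with graded modules in the setting of Lemma \ref{LemmaLocal}, for the nonzero functional $\varphi=\Phi/\chi\in\kappa\otimes W^\perp$.
By that lemma and the localization property of $\Go$,
$$
\res M=(1-s)\alpha+\partial\beta+\gamma ,
$$
where $\alpha\in\Go(B)$, $\beta\in\Go(A)$, and $\gamma$ is a combination of classes of $B$-modules killed by nonzero homogeneous elements of $\Gamma$.
The induction hypothesis applies to $\alpha$ with the bound $r$, and to $\gamma$ with the bound $r-1$.
By \eqref{EqTheta} we conclude that
$\theta_N(M)\in(1-s)\ia_{N-1-r}+\ia_{N-r}\subseteq\ia_{N-r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremRoot}]
Take $N=2m+1$.
Let $E=(D\otimes\LL_N)[\sigma_1,\ldots,\sigma_N]$ be the localization of $E_N$ at the nonzero elements of $Y_N$ fixed by all $\tau_k$, and let $\LL\subseteq\LL_N$ be the fixed field of the $\tau_k$.
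Then $E$ is free of finite rank over the central polynomial ring $Z=\LL[\sigma_1^d,\ldots,\sigma_N^d]$.

Choose a functional $\varphi_0$ that vanishes on $W'$ but not on $W$.
The matrix $(\varphi_i(\Pi_k))$, with $0\leq i\leq m$ and $1\le k\le N$, has rank $m+1$, since the $\Pi_k$ can be specialized independently to arbitrary monomials.
Hence $z_N(\varphi_0),\ldots,z_N(\varphi_m)$ are independent linear forms in the variables of $Z$.
Let $\overline Z$ and $\overline E$ be the quotients of $Z$ and $E$ by $z_N(\varphi_1),\ldots,z_N(\varphi_m)$.
Then $\overline Z$ is a polynomial ring in which $z_N(\varphi_0)\neq0$, the ring $\overline E$ is free over $\overline Z$, and $H_{\overline E}(s)=(1-s^d)^m/(1-s)^N$.

Every finitely generated graded $\overline E$-module $F$ is the localization of a module as in Proposition \ref{PropositionDivisibility}.
So $(1-s)^NH_F=a(s)(1-s^d)^m+b(s)(1-s)^{m+1}$ with $a,b\in\ZZ[s^{\pm1}]$, and
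$$
\frac{\rank_{\overline Z}F}{\rank_{\overline Z}\overline E}=\lim_{s\to1}\frac{H_F(s)}{H_{\overline E}(s)}=a(1)\in\ZZ .
$$
Let $u\in\overline E$ be nonzero and homogeneous.
The left ideal $\overline Eu$ is torsion free over $\overline Z$, so it has positive rank, and therefore the same rank as $\overline E$.
The left annihilator of $u$ then has rank $0$, so it vanishes.
Thus the graded ring $\overline E$ is a domain.

Let $K'$ be the fraction field of $\overline Z$.
Then $D'=\overline E\otimes_{\overline Z}K'$ is a division $K'$-algebra containing $D$.
The coefficients of $t=\sum_k\ell_{k,0}\sigma_k$ commute with $D$.
By \eqref{EqPower}, the element $t^d$ lies in $K'\otimes\Sym^dV$ and is annihilated by $\varphi_1,\ldots,\varphi_m$, but not by $\varphi_0$.
\end{proof}

The step from commuting roots to monomial ideals is due to OpenAI, see \cite[\S2]{O26a} and \cite[\S4]{O26b}.
We repeat it in the form that we need.

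\begin{thm}\label{TheoremEGH}
Let $\Bbbk$ be any field, and let $J\subseteq P=\Bbbk[x_1,\ldots,x_n]$ be a homogeneous ideal containing a regular sequence $f_1,\ldots,f_c$ of forms of degree $d\geq2$.
There is a monomial ideal $L\supseteq(x_1^d,\ldots,x_c^d)$ with the same Hilbert function as $J$ and with $\beta_{i,j}(P/J)\leq\beta_{i,j}(P/L)$ for all $i,j$.
One may take $L$ to be the sum of $(x_1^d,\ldots,x_c^d)$ and a lexsegment ideal.
\end{thm}

\begin{proof}
We may assume that $\Bbbk$ is algebraically closed and that $f_1,\ldots,f_c,x_{c+1},\ldots,x_n$ is a regular sequence.
Let $U=(x_{c+1},\ldots,x_n)_d$.
Then $W=\langle f_1,\ldots,f_c\rangle\oplus U$ is base point free.
Apply Theorem \ref{TheoremRoot} $c$ times, starting from $D=K=\Bbbk$.
At each step extend the scalars of $W$, and let $W'$ be spanned by $U$ and the $d$-th powers of the forms already found.
We obtain a field $K$, a division $K$-algebra $D$, and commuting linear forms $t_1,\ldots,t_c\in D[x]=D\otimes_\Bbbk P$, such that $t_1^d,\ldots,t_c^d$ is a basis of $K\otimes_\Bbbk W$ modulo $K\otimes_\Bbbk U$.
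Set $t_i=x_i$ for $i>c$.

Let $S=K[T_1,\ldots,T_n]$ act on $D[x]$, with $T_i$ acting as right multiplication by $t_i$.
The forms $t_1^d,\ldots,t_c^d,t_{c+1},\ldots,t_n$ are a system of parameters of $K[x]$, hence a regular sequence on $D[x]$.
So $D[x]$ is a finitely generated maximal Cohen--Macaulay $S$-module, that is, a free module.
Its Hilbert series shows that it is generated in degree $0$.
In other words, the map $D\otimes_KS\to D[x]$, $b\otimes T^\alpha\mapsto bt^\alpha$, is bijective.

Order the monomials $t^\alpha$ reverse lexicographically, with $t_1\succ\cdots\succ t_n$, and let $J_D=D\otimes_\Bbbk J$.
For each $\alpha$, the leading coefficients of the elements of $J_D$ with leading monomial $t^\alpha$ form, together with $0$, a left ideal of $D$.
This ideal is $0$ or $D$.
Hence the initial module of $J_D$ is $D\otimes_\Bbbk L$ for a monomial ideal $L\subseteq\Bbbk[T_1,\ldots,T_n]\cong P$, and $L$ has the Hilbert function of $J$.
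For $i\leq c$ the ideal $J_D$ contains a form $t_i^d-\sum_{j>c}b_{ij}t_j$, whose leading monomial is $t_i^d$.
So $L$ contains the required powers.

Tensoring the minimal free resolution of $P/J$ with $D[x]$ gives an $S$-free resolution of $D[x]/J_D$.
It is minimal, since $(T_1,\ldots,T_n)D[x]$ contains all forms of positive degree.
Passing to the initial module does not decrease Betti numbers, hence
$$
\dim_KD\cdot\beta_{i,j}(P/J)=\beta^S_{i,j}(D[x]/J_D)\leq\dim_KD\cdot\beta_{i,j}(P/L).
$$
The last assertion follows from the theorem of Mermin and Murai \cite[Theorem 8.1]{MM11}.
It says that, over any field, the lex-plus-powers ideal has the largest graded Betti numbers among the homogeneous ideals that contain the given powers and have a given Hilbert function.
\end{proof}

\section{Main result}

In this section $\Bbbk$ is any field and $d\geq2$.
The multiplicity of an Artinian algebra is its length.
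We need two lemmas, the first of which produces a linear syzygy.

\begin{lemma}\label{LemmaSyzygy}
Let $J\subseteq P$ be a homogeneous ideal of height $c\geq1$, generated in degrees at most $d$, with $e(P/J)>d^{c+1}/(d+1)$.
Then $J$ is minimally generated by $c$ or $c+1$ forms of degree $d$.
In the second case these forms have a nonzero linear syzygy.
\end{lemma}

\begin{proof}
We may assume that $\Bbbk$ is infinite, so that $J_d$ contains a regular sequence of length $c$.
Let $L\supseteq Q=(x_1^d,\ldots,x_c^d)$ be given by Theorem \ref{TheoremEGH}.
Let $\BB$ be the set of the $d^c$ monomials in $x_1,\ldots,x_c$ outside $Q$.
The \emph{density} of a subset of $\BB$ is its cardinality divided by $d^c$.
For a monomial $u\in P$, let $\bar u$ be obtained by setting $x_{c+1}=\cdots=x_n=1$.
Let $\mathcal L\subseteq\BB$ consist of the multiples of the monomials $\bar u$ with $u\in L$.
The only minimal prime of $L$ is $(x_1,\ldots,x_c)$, and localizing there gives $e(P/J)=e(P/L)=d^c-|\mathcal L|$.
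So $\mathcal L$ has density less than $1/(d+1)$.

The multiples of $u=x_1^{a_1}\cdots x_c^{a_c}\in\BB$ have density
\begin{equation}\label{EqDensity}
\delta(u)=\prod_{i=1}^c\Big(1-\frac{a_i}{d}\Big)\geq d^{-\deg(u)/(d-1)},
\end{equation}
where the inequality holds by concavity of $\log(1-a/d)$ on $0\leq a\leq d-1$.
Hence $\mathcal L$ has no element of degree less than $d$.
It follows that $L$ and $J$ vanish in degrees less than $d$, and that every monomial $u\in L_d\setminus Q$ lies in $\BB$.

Such a monomial has the form $x_i^{d-1}x_j$.
Otherwise $d\geq3$ and all its exponents are at most $d-2$.
If $d=3$, then $\delta(u)=8/27>1/4$.
If $d\geq4$, the exponents can be divided into two groups with sums $k$ and $d-k$, where $2\leq k\leq d-2$, and then
$$
\delta(u)\geq\frac{k(d-k)}{d^2}\geq\frac{2(d-2)}{d^2}>\frac1{d+1}.
$$
Moreover, there is at most one such monomial.
If $u,u'$ were two of them, we would have $\delta(\mathrm{lcm}(u,u'))\leq(1-1/d)\delta(u)$, and the density of $\mathcal L$ would be at least
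$$
\frac{d-1}{d^2}\Big(1+\frac1d\Big)=\frac{d^2-1}{d^3}>\frac1{d+1}.
$$
This proves the first assertion.

Now assume that $J$ has $c+1$ minimal generators and no linear syzygy, so that $\dim L_{d+1}=n(c+1)$.
After permuting $x_1,\ldots,x_c$, the ideal generated by $L_d$ is $L'=Q+(u)$ with $u=x_1^{d-1}x_2$.
Its generators have the linear syzygy $x_2\cdot x_1^d=x_1\cdot u$, and for $d=2$ also $x_1\cdot x_2^2=x_2\cdot u$.
So there is a monomial $v\in L_{d+1}\setminus L'$, and there are at least two if $d=2$.
Let $\BB_v\subseteq\mathcal L$ be the set of multiples of $\bar v$ in $\BB$ that are not divisible by $u$.
The union of the sets $\BB_v$ has density less than
\begin{equation}\label{EqBudget}
\frac1{d+1}-\frac{d-1}{d^2}=\frac1{d^2(d+1)} .
\end{equation}

\underline{Case 1}: $d\geq3$.
Suppose that $\bar v=x_1^{d-1}v'$.
Then $v'$ involves neither $x_1$ nor $x_2$, and has degree at most $2\leq d-1$.
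The multiples of $\bar v$ not involving $x_2$ lie in $\BB_v$, and by \eqref{EqDensity} they have density $d^{-2}\delta(v')\geq d^{-3}$.
Suppose instead that $x_1^{d-1}$ does not divide $\bar v$.
The multiples of $\bar v$ not divisible by $x_1^{d-1}$ lie in $\BB_v$.
They have density $\delta(x_1\bar v)\geq d^{-3}$, because $\deg(x_1\bar v)\leq d+2\leq3(d-1)$.
Both estimates contradict \eqref{EqBudget}.

\underline{Case 2}: $d=2$.
The bound \eqref{EqBudget} is $1/12$.
If $\bar v$ has degree $k$, the density of $\BB_v$ is $2^{-k-1}$ when $\bar v$ involves $x_1$ or $x_2$, and $3\cdot2^{-k-2}$ otherwise.
As $k\leq3$, we must have $k=3$ and be in the first situation.
So $v=\bar v$, and $\BB_v$ has density $1/16$.
The least common multiple of two such monomials $v,v'$ has degree at least $4$ and involves $x_1$ or $x_2$, so $\BB_v\cap\BB_{v'}$ has density at most $1/32$.
Then $\BB_v\cup\BB_{v'}$ has density at least $3/32>1/12$, a contradiction.
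\end{proof}

The second lemma rests on the following result of Huneke and Ulrich \cite[\S5]{HU85}, see also \cite{K86,K95}.
Let $X$ be a generic alternating $r\times r$ matrix, where $r\geq2$, and let $y$ be a generic column vector.
Let $\ih\subseteq T=\Bbbk[X,y]$ be generated by the entries of $Xy$, together with $\Pf X$ if $r$ is even.
Then $\ih$ is perfect of grade $r-1$.

\begin{lemma}\label{LemmaHU}
Let $a$ be a column of $r\geq2$ independent linear forms of $P$, and let $A$ be an alternating $r\times r$ matrix of forms of degree $d-1$.
Assume that the ideal $I$ generated by the entries of $Aa$ has height at least $r-1$.
Put $I'=I$ if $r$ is odd, and $I'=I+(\Pf A)$ if $r$ is even.
Then $P/I'$ is Cohen--Macaulay of codimension $r-1$, and
$$
e(P/I')=\frac{d^r-(-1)^r}{d+1}.
$$
If $r$ is even, then $I'/I\cong P/(a)$ up to a shift.
\end{lemma}

\begin{proof}
Grade $T$ by $\deg X_{ij}=d-1$ and $\deg y_i=1$, and map it to $P$ by $X\mapsto A$, $y\mapsto a$.
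The ideal $\ih P=I'$ is proper and has grade at least $r-1$.
By \cite[Theorem 3.5]{BV88}, the minimal resolution of $T/\ih$ specializes to a resolution of $P/I'$.
Hence $P/I'$ is Cohen--Macaulay of codimension $r-1$, its multiplicity does not depend on $P$, $A$ or $a$, and $\Tor_1^T(T/\ih,P)=0$.

Let $r$ be even.
The Pfaffian adjoint of $X$ shows that $y_i\Pf X\in(Xy)$ for all $i$.
Since the prime ideal $(y)$ contains $(Xy)$ but not $\Pf X$, we get $(Xy):\Pf X=(y)$.
So, up to a shift, there is an exact sequence $0\to T/(y)\to T/(Xy)\to T/\ih\to0$.
It stays exact after tensoring with $P$, which gives $I'/I\cong P/(a)$.

To compute the multiplicity we may take $\Bbbk$ algebraically closed, $P=\Bbbk[a_1,\ldots,a_r]$, and $A$ general.
Then $Aa$ is a general section of the globally generated bundle
$$
\Omega^1_{\mathbb P^{r-1}}(d+1)=\ker\big(\OO(d)^r\to\OO(d+1)\big)
$$
of rank $r-1$.
Its zero scheme is finite, and its length is the top Chern number.
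This is the coefficient of $\xi^{r-1}$ in $(1+d\xi)^r/(1+(d+1)\xi)$, namely
$$
\sum_{i=0}^{r-1}\binom ri d^i(-d-1)^{r-1-i}=\frac{d^r-(-1)^r}{d+1}.
$$
Here $I'/I$ has finite length, so this number is $e(P/I')$.
\end{proof}

We can now answer Question \ref{Question}.

\begin{thm}\label{Theorem}
Let $P$ be a polynomial ring over any field.
Let $J\subseteq P$ be a homogeneous ideal of height $c$, generated in degrees at most $d$, where $d\geq2$, and let $G=P/J$.
Assume that
$$
e(G)>\frac{d^{c+1}}{d+1}.
$$
Then $G$ is Cohen--Macaulay, and
$$
e(G)=\frac{d^{c+1}+d^{c-2j}}{d+1}
$$
for an integer $0\leq j\leq c/2$.
The ideal $J$ is minimally generated by $c$ forms of degree $d$ if $j=0$, and by $c+1$ forms of degree $d$ if $j\geq1$.
\end{thm}

\begin{proof}
We argue by induction on $c$.
If $c=0$, then $J=0$ and the statement holds with $j=0$.
Let $c\geq1$ and apply Lemma \ref{LemmaSyzygy}.
If $J$ has $c$ generators, then $G$ is a complete intersection of multiplicity $d^c$, and the statement again holds with $j=0$.

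Otherwise $\dim J_d=c+1$, and the kernel of $P_1\otimes_\Bbbk J_d\to P_{d+1}$ contains a nonzero tensor.
Write it as $\sum_{i=1}^ra_i\otimes g_i$ with $r$ minimal.
Then the $a_i$ are linearly independent, so are the $g_i$, and $r\geq2$.
Complete the $g_i$ to a basis $g_1,\ldots,g_{c+1}$ of $J_d$.
The syzygies of $a_1,\ldots,a_r$ are generated by the Koszul relations, so $(g_1,\ldots,g_r)^{\mathsf T}=Aa$ for an alternating matrix $A$ of forms of degree $d-1$.
The ideal $J$ is obtained from $I=(g_1,\ldots,g_r)$ by adding $c+1-r$ forms, so $I$ has height at least $r-1$.

Let $I'$ be as in Lemma \ref{LemmaHU}, and let $\mathbf g=g_{r+1},\ldots,g_{c+1}$.
The ideal $I'+(\mathbf g)$ contains $J$, so it has height at least $c$.
Hence $\mathbf g$ is a regular sequence on the Cohen--Macaulay ring $P/I'$.
Thus $G''=P/(I'+(\mathbf g))$ is Cohen--Macaulay of codimension $c$, and
\begin{equation}\label{EqQuotient}
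e(G'')=\frac{d^{c+1}-(-1)^rd^{c+1-r}}{d+1}.
\end{equation}

\underline{Case 1}: $r$ is odd.
Then $G=G''$, and the statement holds with $j=(r-1)/2$.
Note that $1\leq j\leq c/2$, because $3\leq r\leq c+1$.

\underline{Case 2}: $r$ is even.
Let $G'=P/(a,\mathbf g)$.
Since $\mathbf g$ is regular on $P/I'$, the sequence $0\to I'/I\to P/I\to P/I'\to0$ stays exact modulo $\mathbf g$.
Up to a shift of the first term, it becomes
$$
0\to G'\to G\to G''\to0 .
$$
By \eqref{EqQuotient} we have $e(G'')<d^{c+1}/(d+1)<e(G)$.
This forces $\dim G'=\dim G$ and $e(G)=e(G')+e(G'')$.
So $G'$ is the quotient of the polynomial ring $P/(a)$ by an ideal of height $c'=c-r\geq0$ generated by forms of degree $d$, and
$$
e(G')>\frac{d^{c+1}}{d+1}-\frac{d^{c+1}-d^{c+1-r}}{d+1}=\frac{d^{c'+1}}{d+1}.
$$
By induction, $G'$ is Cohen--Macaulay and $e(G')=(d^{c'+1}+d^{c'-2j'})/(d+1)$ for some $0\leq j'\leq c'/2$.
Therefore $G$ is an extension of two Cohen--Macaulay modules of the same dimension, so it is Cohen--Macaulay.
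Finally,
$$
e(G)=e(G')+e(G'')=\frac{d^{c+1}+d^{c-r-2j'}}{d+1},
$$
and the statement holds with $j=j'+r/2$, which satisfies $1\leq j\leq c/2$.
\end{proof}

The numbers $e_j(c,d)$ decrease with $j$ and exceed $d^{c+1}/(d+1)$.
So the main theorem of \cite{S19} extends to all graded algebras.

\begin{cor}
Let $G$ be a standard graded algebra over any field, of codimension $c\geq2$ and defined in degrees at most $d$.
If $G$ is not a complete intersection, then \eqref{EqOld} holds, and equality forces $G$ to be a Cohen--Macaulay almost complete intersection.
If $c\geq4$ and the inequality is strict, then $e(G)\leq d^c-(d-1)(d^{c-2}+d^{c-4})$.
\end{cor}

\begin{example}
For $c=6$ and $d=2$, the only possible multiplicities above $42$ are $64,48,44,43$.
Hence, if a numerical semigroup has $7$ minimal generators and the smallest is $45$, $46$ or $47$, its tangent cone needs an equation of degree at least $3$.
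The bound \eqref{EqOld} does not detect this.
The quadratic semigroup $\langle11,13,14,15,19\rangle$ is cited in \cite{S19} for having a Cohen--Macaulay almost complete intersection tangent cone that does not attain \eqref{EqOld}.
Theorem \ref{Theorem} explains this, since $11=e_2(4,2)$.
\end{example}

\section{The extremal cases}

We now show that neither the list of values nor the threshold in Theorem \ref{Theorem} can be improved.
For the values, monomial curves suffice.
The case $j=1$ of the next result was obtained in \cite{S19}.

\begin{prop}\label{PropositionCurves}
Let $d\geq2$ and $0\leq j\leq c/2$.
There is a numerical semigroup whose tangent cone has codimension $c$, is defined by forms of degree $d$, and has multiplicity $e_j(c,d)$.
\end{prop}

\begin{proof}
We use the following observation.
A surjection from a one-dimensional Cohen--Macaulay graded algebra onto a one-dimensional graded algebra of the same multiplicity is an isomorphism, since its kernel has finite length.

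We first treat the case $c=2j$.
If $c=0$, take $\Lambda=\mathbb N$.
Otherwise set
$$
n_i=d^c+\frac{1-(-d)^{c-i}}{d+1}\qquad(0\leq i\leq c).
$$
The smallest of these integers is $n_0=(d^{c+1}+1)/(d+1)=e_j(c,d)$.
Since $n_c=d^c$ and $n_{c-1}=d^c+1$, they generate a numerical semigroup $\Lambda$.
They satisfy
\begin{gather*}
dn_1=dn_0+n_c,\qquad (d-1)n_c+n_{c-1}=(d+1)n_0,\\
dn_{i+1}=(d-1)n_i+n_{i-1}\qquad(1\leq i\leq c-1).
\end{gather*}
Taking initial forms of the corresponding binomials, we see that the tangent cone is a quotient of $\Bbbk[x_0,\ldots,x_c]/I$, where $I$ is generated by
$$
x_1^d,\qquad x_{i+1}^d-x_i^{d-1}x_{i-1}\quad(1\leq i\leq c-1),\qquad -x_c^{d-1}x_{c-1}.
$$
These are the entries of $A\,(x_0,\ldots,x_c)^{\mathsf T}$, where $A$ is the alternating matrix whose nonzero entries above the diagonal are $A_{i,i+1}=x_{i+1}^{d-1}$.
The radical of $I$ is $(x_1,\ldots,x_c)$.
By Lemma \ref{LemmaHU} with $r=c+1$, the ring $\Bbbk[x_0,\ldots,x_c]/I$ is Cohen--Macaulay of dimension $1$ and multiplicity $n_0$.
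So it is the tangent cone.

Since $e_j(c+1,d)=d\,e_j(c,d)$, it remains to pass from $c$ to $c+1$.
We do this by gluing, as is done in \cite[\S2]{HS17} for $d=2$.
Let $\Lambda=\langle n_0,\ldots,n_c\rangle$ have smallest generator $n_0$ and a Cohen--Macaulay tangent cone $G$ defined in degree $d$.
Choose $b\in\Lambda$ coprime to $d$ with $b>d\max_in_i$, and let $\Lambda'=\langle dn_0,\ldots,dn_c,b\rangle$.
Write $b=\sum_i\alpha_in_i$, so that $\sum_i\alpha_i>d$.
The relations of $\Lambda$ hold for $dn_0,\ldots,dn_c$, and the new relation $x_{c+1}^d-\prod_ix_i^{\alpha_i}$ has initial form $x_{c+1}^d$.
Hence $G[x_{c+1}]/(x_{c+1}^d)$ surjects onto the tangent cone of $\Lambda'$.
Both rings have multiplicity $dn_0$, so they are isomorphic.
\end{proof}

\begin{prop}\label{PropositionThreshold}
Let $c\geq1$ and $d\geq2$.
Over every field there is a standard graded algebra of codimension $c$, defined by forms of degree $d$, that has multiplicity $\lfloor d^{c+1}/(d+1)\rfloor$ and is not Cohen--Macaulay.
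\end{prop}

\begin{proof}
Let $c$ be odd and put $r=c+1$.
Let $A$ be the alternating matrix with $A_{ij}=X_{ij}^{d-1}$ for $i<j$, over the standard graded ring $P=\Bbbk[X,y]$, and let $I=(Ay)$.
The generic ideal $(Xy)$ contains $(y)\ih$, so it has height at least $r-1$.
The same holds for $I$, because the substitution $X_{ij}\mapsto X_{ij}^{d-1}$ is flat.
By Lemma \ref{LemmaHU}, the ring $P/I$ has codimension $c$ and multiplicity $(d^{c+1}-1)/(d+1)$.
It has the associated prime $(y)$ of height $c+1$, so it is not Cohen--Macaulay.

If $c$ is even, take the example $G$ of codimension $c-1$ and form $G[z]/(z^d)$.
This ring is not Cohen--Macaulay and has multiplicity $(d^{c+1}-d)/(d+1)$.
\end{proof}

We end with a comment on the scope of Section \ref{SectionPowers}.

\begin{remark}
In characteristic zero, \cite{O26a,O26b} treat regular sequences of arbitrary degrees.
Our argument uses the equality of the degrees in order to work with a single base point free system $W$.
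For unequal degrees, \cite{O26a} encodes the relations of higher degree by quadratic relations among auxiliary linear forms.
We have not carried out that step in positive characteristic, and we make no claim about the two conjectures in that case.
\end{remark}

\end{document}
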